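\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Lex}{\operatorname{Lag}^{\mathrm{ex}}}
\newcommand{\Lf}{\operatorname{Lag}^{\mathrm{f}}}

\title[Exact Lagrangians in overtwisted symplectisations]{Flexibility and rigidity of exact Lagrangian surfaces in overtwisted symplectisations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the full parametric h-principle for closed exact Lagrangian embeddings into the symplectisation of the complement of an overtwisted disc in a contact three-manifold. In particular, these Lagrangians are classified up to Hamiltonian isotopy by formal data. We also show that the disc must be removed: the symplectisation of an overtwisted three-sphere contains exact Lagrangian tori that are formally isotopic but not Hamiltonian isotopic.
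\end{abstract}
\maketitle

\section{Introduction}

Gromov proved that the symplectic vector space contains no closed exact Lagrangian \cite{Gr1}. His argument can fail in the symplectisation $SY=(\R_\tau\times Y,d(e^\tau\alpha))$ of a contact manifold, because holomorphic curves may escape through the concave end. Muller found a closed exact Lagrangian in a six-dimensional symplectisation \cite{Mul}. Murphy \cite{Mur} produced many more in dimensions at least six, using the Lagrangian caps of Eliashberg--Murphy \cite{EMu}.

The h-principle for caps is not available in dimension four. Nevertheless, Dimitroglou Rizell constructed exact Lagrangian tori and Klein bottles in the symplectisation of every overtwisted contact three-manifold \cite[Theorem 1.1]{DR1}. His tori are smoothly unknotted, and he asked whether knotted ones exist. Later he showed that totally real concordances can be approximated by Lagrangian ones after stabilising their ends \cite{DR2}. These are existence results. Here we study the whole space of exact Lagrangian embeddings, and in particular the question of uniqueness.

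\subsection{First result: The parametric h-principle}
Let $\Sigma$ be a closed connected surface, not necessarily orientable. A {\bf formal Lagrangian embedding} into $X=SY$ is a smooth embedding $\phi\colon\Sigma\to X$ together with a homotopy of monomorphisms $T\Sigma\to\phi^*TX$ from $d\phi$ to one with Lagrangian image. These form a space $\Lf(\Sigma,X)$, whose paths are called formal isotopies. By using constant homotopies, we regard the exact Lagrangian embeddings as a subspace $\Lex(\Sigma,X)$.

A contact manifold is {\bf overtwisted at infinity} if the complement of every compact subset is overtwisted. The main example is the complement of a standard overtwisted disc $\Delta$ in any contact three-manifold, since $\Delta$ has arbitrarily close parallel copies.

\begin{thm}\label{thm:flex}
Let $Y$ be a connected co-oriented contact three-manifold that is overtwisted at infinity. For every closed connected surface $\Sigma$, the inclusion
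$$\Lex(\Sigma,SY)\hookrightarrow\Lf(\Sigma,SY)$$
is a weak homotopy equivalence.
\end{thm}

\begin{cor}\label{cor}
Let $Y$ be a connected contact three-manifold with an overtwisted disc $\Delta$.
\begin{enumerate}
\item Two exact Lagrangian embeddings of $\Sigma$ into $S(Y\setminus\Delta)$ are Hamiltonian isotopic there if and only if they are formally isotopic there.
\item Every formal Lagrangian embedding into $SY$ is formally isotopic to an exact one. In particular, every embedded torus in a ball of $SY$, however knotted, is smoothly isotopic to an exact Lagrangian.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) holds because exact Lagrangian isotopies extend to Hamiltonian isotopies. For (2), the projection of a surface to $Y$ misses a ball, so a smooth isotopy moves the surface into $S(Y\setminus\Delta)$. Finally, the differential of an embedded torus in $\R^4$ is a map to the Stiefel manifold $S^3\times S^2$. It is null-homotopic because the normal Euler number vanishes, so the torus has a formal Lagrangian structure.
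\end{proof}

\subsection{Second result: Rigidity when no disc is removed}
One would like to have Theorem \ref{thm:flex} for all overtwisted $Y$. After all, every compact subset of $SY$ has an entire overtwisted concave end in its complement. This statement is false. Let $\xi_{ot}$ be the contact structure on $S^3$ obtained from the standard one by a half Lutz twist along a Hopf fibre.

\begin{thm}\label{thm:rigid}
The symplectisation of $(S^3,\xi_{ot})$ contains two smoothly unknotted exact Lagrangian tori of vanishing Maslov class that are formally isotopic but not Hamiltonian isotopic, even as unparametrised submanifolds.
\end{thm}

The disc thus plays the same role as the fixed disc in Eliashberg's classification of overtwisted structures \cite{El}. Our example is suggested by the theorem of Chekanov and Vogel \cite[Theorem 3.18]{Vo} that $(S^3,\xi_{ot})$ contains non-isotopic overtwisted discs, although the proof does not use that theorem. For closed $Y$ we do not obtain a classification, and the following remains open.

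\begin{quest}
If $Y$ is closed and overtwisted, is every closed exact Lagrangian in $SY$ Hamiltonian isotopic into $S(Y\setminus\Delta)$ for \emph{some} overtwisted disc $\Delta$?
\end{quest}

\subsection{Main tricks used in the proofs}
In \cite{DR1}, a Lagrangian is made exact by pushing an annulus along a flow under which it never meets the rest of the surface. We develop a version of this idea for a strip with two ends. A formal Lagrangian can be made Lagrangian outside of finitely many rectangles, which come in pairs of opposite symplectic area. We join such a pair by a strip, and cancel the two areas by winding the strip many times around a thin family of circles. (That thin annuli can absorb large displacements is familiar from Guth's embeddings \cite{Gu}.) The family of circles is provided by two overtwisted discs. The construction is linear in the area to be cancelled, which is why it works with parameters.

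For Theorem \ref{thm:rigid} we use Luttinger surgery \cite{Lu}, as in the proof that Lagrangian tori in $\C^2$ have vanishing linking class; see \cite{EP}. Surgery on an exact torus with odd linking class gives a cobordism that induces zero on embedded contact homology. If the torus could be moved into each of two special positions, then this cobordism would preserve two primitives of the contact cycle. Their difference is a non-zero homology class.

\section{Prerequisites}

We write $\lambda=e^\tau\alpha$ and $\omega=d\lambda$. The pair $(SY,\lambda)$ does not depend on the contact form, and co-oriented contact embeddings lift to embeddings that preserve $\lambda$.

\subsection{Polarised embeddings}
A {\bf polarisation} of an embedding $\phi\colon\Sigma\to X$ is a Lagrangian subbundle $N\subset\phi^*TX$ transverse to $T\Sigma$. Define $B\colon T\Sigma\to N$ by $\omega(Bv,v')=-\frac12\omega(v,v')$. Then
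\begin{equation}\label{eq:formal}
v\mapsto v+sBv,\qquad s\in[0,1],
\end{equation}
is a formal Lagrangian structure on $\phi$. At points where $\phi$ is Lagrangian this homotopy is constant, regardless of $N$.

\begin{lma}\label{lma:pol}
Every map $(D^n,\partial D^n)\to(\Lf,\Lex)$ is homotopic, as a map of pairs, to a smooth family of polarised embeddings that are exact Lagrangian near $\partial D^n$.
\end{lma}
\begin{proof}
Fix a compatible almost complex structure $J$ with metric $g$. On a totally real plane $V$ write $\omega=g(A\,\cdot,\cdot)$, so that $A^2=-c^2$ with $c^2<1$. The plane
$$N(V)=\bigl\{Jv-(1+\sqrt{1-c^2})^{-1}Av:\ v\in V\bigr\}$$
is Lagrangian and transverse to $V$. By appending the path \eqref{eq:formal}, we can therefore convert formal totally real embeddings continuously into formal Lagrangian ones. The claim now follows from Gromov's theorem that totally real embeddings satisfy the parametric h-principle; see \cite[\S2.4.5]{Gr2} and \cite[\S19.4]{EMi}.
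\end{proof}

A polarisation identifies $\phi^*TX$ with $T\Sigma\oplus T^*\Sigma$. Moser's argument extends this identification to a symplectic embedding of a neighbourhood of the zero section in
\begin{equation}\label{eq:nbhd}
(T^*\Sigma,\,-d\lambda_{can}+\pi^*\phi^*\omega).
\end{equation}
In compact families the neighbourhood can be taken of uniform size. The graph of a $C^0$-small one-form $\nu$ is again polarised by the fibres, and the pull-back of $\lambda$ to it is $\phi^*\lambda-\nu$ up to an exact form. Hence \emph{any sufficiently $C^0$-small change of $\phi^*\lambda$ modulo exact forms is realised by a homotopy of polarised embeddings.}

\subsection{An overtwisted model}\label{sec:model}
Take two copies of the disc $\{r\le5\pi/4\}$ with polar coordinates $(r,\theta)$, and on each put
$$u=-\cos r,\qquad\beta=r\sin r\,d\theta.$$
On $\{r>\pi/2\}$ the form $\beta/u$ is a Liouville form whose Liouville field $Z$ is radial and points out of the boundary. Join the two discs by a Weinstein one-handle attached at the boundary points $\theta=0$. This extends $\beta/u$, and we extend $u$ as a positive function. We obtain a disc $F$ such that
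$$\alpha=u\,dz+\beta$$
is a contact form on $F\times\R_z$ and $Z$ points out of $\partial F$.

The two radii $\{\theta=0\}$ and the core of the handle form a Legendrian arc $\Lambda\subset F\times\{0\}$ from one centre to the other. Let $\Lambda_{mid}\subset\Lambda$ be the subarc between the two points $r=\pi$. Note that $u>0$ on $\Lambda_{mid}$.

\begin{lma}\label{lma:slab}
Every overtwisted contact three-manifold $Y'$ contains an embedded closed disc $F_\infty$ such that $F\times[-1,\infty)$ admits a proper contact embedding into $Y'\setminus F_\infty$, with relatively compact image in $Y'$.
\end{lma}
\begin{proof}
Every contact ball embeds into $Y'$ by \cite[Corollary 1.4]{BEM}. So we may assume that $F\times[-1,1]\subset Y'$, and we put $F_\infty=F\times\{1\}$.

Let $\kappa(z)$ be non-increasing, equal to $1$ for $z\le1/2$, and zero exactly for $z\ge1$. The contact vector field with Hamiltonian $u\kappa(z)$ equals $\kappa\partial_z+\kappa'Z$ wherever $u\neq0$. Hence its $z$-component is $\kappa$ everywhere, and its forward flow never leaves through $\partial F\times[-1,1]$. Send $(y,z)$ to the image of $(y,0)$ under the time-$z$ flow.
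\end{proof}

\begin{lma}\label{lma:unknot}
There is a Legendrian knot $U\supset\Lambda$ in the interior of $F\times[-1,\infty)$ that is Legendrian isotopic there to the standard unknot, and that satisfies $U\setminus\Lambda\subset\{z<0\}$.
\end{lma}
\begin{proof}
Near a centre, the Legendrian condition reads $dz=r\tan r\,d\theta$. Continue $\Lambda$ through each centre along $\theta=\pi-e^{-1/r}$. This continuation is smooth and enters $\{z<0\}$. Close up the arc inside $\{z<0\}$ to a topologically trivial Legendrian knot in a thin, hence tight, ball around $\Lambda$. By Eliashberg--Fraser \cite{EF}, this knot is an iterated stabilisation of the standard unknot.

A stabilisation of either sign is undone by a connected sum with the suitably oriented boundary of an overtwisted disc in the complement of the ball; see \cite[Lemma 2.7]{DR1}. We use discs $\{r\le\pi\}\times\{z\}$ with $z$ close to $-1/2$, and connecting arcs in $\{z<0\}$.
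\end{proof}

On the symplectisation of the model put $t=e^\tau u$. Over each of the two discs also put $p=e^\tau r\sin r$, so that
$$\lambda=t\,dz+p\,d\theta .$$
Let $\ell_1,\ell_2$ be the lines $\{r=0,\ z=0\}$ over the two centres. Along them $t=-e^\tau$. Near $\ell_i$ we have Darboux coordinates
\begin{equation}\label{eq:darboux}
(t,z,x,y),\qquad x+iy=\sqrt{2p}\,e^{i\theta},\qquad\omega=dt\wedge dz+dx\wedge dy .
\end{equation}
In these coordinates the Lagrangian $\R\times U$ is a graph $\{z=\partial_tf,\ y=\partial_xf\}$. By Lemma \ref{lma:unknot}, the function $f(t,x)$ can be chosen to satisfy
\begin{equation}\label{eq:tilt}
f=0\ \text{ for }x\ge0,\qquad\partial_tf<0\ \text{ for }x<0.
\end{equation}

\subsection{Embedded contact homology}\label{sec:ech}
This subsection is needed only for Theorem \ref{thm:rigid}. Coefficients are in $\Z/2$.

For a non-degenerate contact form and a generic $J$, the complex $ECC(Y,\alpha)$ is generated by finite sets of embedded Reeb orbits with multiplicities, where hyperbolic orbits have multiplicity one. The differential counts holomorphic currents of ECH index $I=1$. The generators of action less than $A$ span a subcomplex $ECC^A$. The empty set $\emptyset$ is a cycle, which is non-zero in homology if $Y$ has an exact filling. We grade null-homologous generators so that $I(\emptyset)=0$. Then $I$ has the parity of the number of positive hyperbolic orbits. We use the following facts.

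{\bf (E1)} The homology $ECH(Y)$ is isomorphic to monopole Floer cohomology \cite{Ta}. The isomorphism preserves the gradings by homotopy classes of plane fields, where $\emptyset$ lies in the class of the contact structure \cite{CG}.

{\bf (E2)} By \cite{KM}, a smooth cobordism $W$ therefore induces a map $\Phi(W)$ from the $ECH$ of its top to that of its bottom. This map is a sum over spin$^c$ structures. It respects composition and commutes with the $U$-map.

The group of $S^3$ has rank one in every second degree, starting with that of the standard contact structure, and is zero otherwise. The group of $S^1\times S^2$ lives in the torsion spin$^c$ structure and has rank one in every degree from some lowest degree on; there $\ker U$ consists of the two lowest degrees. If $W$ is a cobordism from $S^3$ to $S^3$ with $b_1=b_2=0$, then each spin$^c$ structure contributes the identity \cite[\S39.1]{KM}.

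{\bf (E3)} Let $W$ be an exact symplectic cobordism, and let $J$ be a compatible almost complex structure that is cylindrical and generic on the ends. For each $A$ there is a chain map $\Phi_J$ between the complexes $ECC^A$ that is compatible with $\Phi(W)$. It satisfies $\Phi_J\emptyset=\emptyset$, and $\langle\Phi_J\Theta_+,\Theta_-\rangle\ne0$ only if there is a broken $J$-holomorphic current from $\Theta_+$ to $\Theta_-$ \cite[Theorem 1.9]{HT}.

For a path $J_s$ fixed on the ends, we have $\Phi_{J_0}-\Phi_{J_1}=\partial K+K\partial$, where non-zero coefficients of $K$ likewise give broken $J_s$-holomorphic currents \cite[\S6]{Hu}. In particular, by exactness, $K\emptyset$ is a multiple of $\emptyset$.

Finally we recall Hutchings' knot filtration \cite[\S5]{Hu}. Let $\gamma\subset S^3$ be an elliptic orbit with rotation number $\rot(\gamma)$ in the Seifert framing. For $\Theta'$ not containing $\gamma$, put
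$$\FF_\gamma(\gamma^m\Theta')=m\rot(\gamma)+\lk(\Theta',\gamma).$$

\begin{lma}\label{lma:filt}
Let $W$ be an exact cobordism with $b_1=b_2=0$ between constant multiples of a contact form on $S^3$. Suppose that its completion contains an embedded $J$-holomorphic cylinder that equals $\R\times\gamma$ on both ends. Then $\FF_\gamma(\Theta_+)\ge\FF_\gamma(\Theta_-)$ for every broken $J$-holomorphic current from $\Theta_+$ to $\Theta_-$.
\end{lma}
\begin{proof}
The argument of \cite[\S5]{Hu} applies. It suffices to treat an irreducible curve in one level, other than the cylinder. Let $\zeta_\pm$ be its slices far out on the ends. Since the rational homology of $W$ is that of $S^3$, the intersection number with the cylinder is $\lk(\zeta_+,\gamma)-\lk(\zeta_-,\gamma)$, and it is non-negative. A positive end at the $m$-fold cover of $\gamma$ winds at most $m\rot(\gamma)$ times around $\gamma$, and a negative end at least that many times.
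\end{proof}

\section{Proof of Theorem \ref{thm:flex}}

Let $\phi_k$, $k\in D^n$, be a family as in Lemma \ref{lma:pol}, where $n\ge0$. We must deform it into $\Lex$, while keeping it in $\Lex$ for $k\in\partial D^n$. All constructions below depend smoothly on $k$.

\subsection{Concentrating the symplectic area}
Let $R\subset\Sigma$ be a rectangle with coordinates $(t,x)\in[0,1]\times[-\delta,\delta]$. A {\bf box} over $R$ is a family of symplectic embeddings
$$\bigl(\{(t,z,x,y):(t,x)\in R,\ |z|,|y|\le2\epsilon\},\ dt\wedge dz+dx\wedge dy\bigr)\hookrightarrow X$$
that meet $\phi_k(\Sigma)$ exactly in $\phi_k(R)$, and in which
$$\phi_k(t,x)=(t,\ q_k(t)\rho(x),\ x,\ 0).$$
Here $q_k$ takes values in $[0,\epsilon]$ and is supported in a fixed compact subset of $(0,1)$. The function $\rho$ is non-decreasing from $0$ to $1$, with $\rho'$ supported in $(0,\delta)$.

On $R$ we then have $\phi_k^*\omega=q_k\rho'\,dt\wedge dx$. We call $q_k$ the {\bf density} and $\int q_k\,dt$ the {\bf mass} of the box. The formal structure over $R$ is the one given by the polarisation $\langle\partial_z,\partial_y\rangle$.

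\begin{lma}\label{lma:boxes}
After a homotopy that is constant near $\partial D^n$, there is an open disc $O\subset\Sigma$ with the following properties.
\begin{itemize}
\item The form $\phi_k^*\lambda$ is exact near $\Sigma\setminus O$.
\item The embedding $\phi_k$ is Lagrangian outside of finitely many disjoint rectangles in $O$, over which there are disjoint boxes.
\item The boxes are grouped in pairs that have equal masses for all $k$, and whose coordinates $(t,x)$ induce opposite orientations of $O$.
\end{itemize}
\end{lma}
\begin{proof}
Subtract exact forms from $\phi_k^*\lambda$ to obtain one-forms $\eta_k$ that vanish for $k$ near $\partial D^n$. We may change $\eta_k$ by exact forms and by $C^0$-small forms.

\emph{Step 1 (Exactness near a skeleton):} If $\eta_k$ vanishes at all points of a compact set, then cutting it off near that set is a $C^0$-small change. After subtracting exact forms, $\eta_k$ vanishes at a chosen point. So we may assume that it vanishes near a small closed disc. Attach disjoint arcs to this disc such that the complement $O$ of the union is an open disc.

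Replace each arc by a very long arc that meanders in a fixed band around it. By Stokes' theorem, the integral of $\eta_k$ along the new arc is bounded independently of its length. Hence a $C^0$-small change, supported in the band, makes this integral zero. After subtracting exact forms supported near the arcs, $\eta_k$ vanishes at all points of the arcs, and we cut it off again. All these operations can be chosen linear in $\eta_k$.

In suitable coordinates $(t,x)$ on $O\cong\R^2$ we now have $\phi_k^*\omega=s_k\,dt\wedge dx$, where $s_k$ is supported in $(0,1)^2$ and has integral zero.

\emph{Step 2 (Discretisation):} Choose $b(t)\ge0$ supported in $(0,1)$ with integral one, and $C_k\geq 0$ vanishing near $\partial D^n$, such that $C_kb(t)\ge|s_k(t,x)|$. Cut the square into $M$ rows, and put
$$P_i(t)=\int_{(i-1)/M}^{i/M}\bigl(s_k(t,x)+C_kb(t)\bigr)\,dx\ \ge0,\qquad m_i=\int P_i\,dt .$$
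Then $\sum m_i=C_k$.

In the $i$-th row choose $2M$ disjoint thin rectangles $R^\pm_{ij}$, $j=1,\dots,M$, of full length in $t$. Centre their $x$-coordinates, and reverse the $x$-coordinate on $R^-_{ij}$. Let $\sigma_k$ be the two-form supported in these rectangles that equals $q\rho'\,dt\wedge dx$ in their coordinates, where
$$q=P_i/M\ \text{ on }R^+_{ij},\qquad q=m_jb/M\ \text{ on }R^-_{ij}.$$
We pair $R^+_{ij}$ with $R^-_{ji}$. Both have mass $m_i/M$.

For each $t$, the $x$-integral of $\sigma_k$ across the $i$-th row is $P_i-C_kb/M$, which is also that of $s_k$. Integration in $x$ therefore gives a compactly supported primitive $\nu_k$ of $\phi_k^*\omega-\sigma_k$ of size $O(1/M)$. Replace $\phi_k$ by the graph of $\nu_k$.

After a fibrewise translation, the new embedding has a neighbourhood \eqref{eq:nbhd} whose size is independent of large $M$, whereas the densities tend to zero. Over a rectangle the symplectic form is
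$$dt\wedge dz+dx\wedge dy+q\rho'\,dt\wedge dx=dt\wedge d(z+q\rho)+dx\wedge dy.$$
Taking $z+q\rho$ as the new $z$-coordinate gives the box.
\end{proof}

\subsection{Cancelling a pair of boxes}

\begin{prp}\label{prp:cancel}
Let $R_1,R_2$ be a pair of rectangles in a family as in Lemma \ref{lma:boxes}. There is a formal isotopy of the family, supported in a compact subset of $O$, after which $\phi_k$ is also Lagrangian on $R_1\cup R_2$, with constant formal structure there. It keeps $\phi_k$ Lagrangian outside of the rectangles, and the other boxes remain boxes. For $k$ near $\partial D^n$ it is a Lagrangian isotopy.
\end{prp}
\begin{proof}
Let $m=m(k)\geq 0$ be the common mass. The projections to $Y$ of all the surfaces and boxes lie in a compact set. Apply Lemma \ref{lma:slab} in its complement. From now on we work in $S(Y\setminus F_\infty)$, and $\tau$ denotes the coordinate of Subsection \ref{sec:model}. The sets
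$$E_{\tau'}=(-\infty,\tau']\times F\times[0,\infty)$$
are closed, and any given compact set is disjoint from $E_{\tau'}$ for $\tau'\ll0$.

\emph{Step 1 (Push a finger into the concave end):}
Write $\zeta=a+ib\in\C^2$, with $a,b\in\R^2$. The cone $Q=\{\zeta\ne0:\ b_1\ge-|\zeta|/2\}$ is the symplectisation of a closed ball in the standard contact sphere, and $\R^2\setminus0\subset Q$ is the cylinder over the standard unknot. By Lemma \ref{lma:unknot} there is a contact embedding of this ball into the model whose lift $j\colon Q\to X$ takes $\R^2\setminus0$ to $\R\times U$.

Choose a point $v\in O$ outside of the rectangles, and coordinates $a=(a_1,a_2)$ centred at $v$. For small $\delta>0$ put
$$V=\{\zeta\in Q:\ |a_1|\le\delta,\ |\zeta_2|\le\delta,\ b_1\le1+\delta\}.$$
We claim that there are symplectic embeddings $j_k\colon V\to S(Y\setminus F_\infty)$, disjoint from the boxes, such that $j_k=j$ near $0$, such that $j_k(a+ie_1)=\phi_k(a)$, and such that no other point of $V$ is mapped to $\phi_k(\Sigma)$.

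Near $ie_1$ we take Darboux charts that extend $\phi_k$. For one value of $k$, extend the resulting map to an embedding of the segment $(0,1]\cdot ie_1$ whose interior avoids the surface and the boxes. This is possible since $Y\setminus F_\infty$ is connected. As $D^n$ is contractible, isotopy extension gives such arcs for all $k$. Extend the symplectic framings along the arcs and apply Moser's argument relative to the two ends. For small $\delta$ this proves the claim.

Let $H=H_1(a_1)H_2(|\zeta_2|)$, where both factors are supported in $(-\delta,\delta)$ and satisfy $-\delta\le H_1'\le1$ and $0\le H_2\le1$. We also require that $H=a_1$ for $|a_1|,|\zeta_2|\le c$, for some small $c>0$. With the appropriate sign convention, the time-$s$ flow of any function $G(a_1,|\zeta_2|)$ acts by
$$a+ie_1\ \mapsto\ \bigl(a_1+i(1-s\,\partial_1G(a)),\ e^{i\vartheta}a_2\bigr)$$
for some angle $\vartheta=\vartheta(s,a)$. For small $\varepsilon>0$ we take
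$$G=H-\tfrac c2\,\varepsilon^2H(\cdot/\varepsilon).$$
We check that the moving points stay in $V$. Outside of the support of the second term, $a\ne0$ and $0\le b_1\le1+\delta$. On that support,
$$b_1=1-s+\tfrac c2s\varepsilon(\partial_1H)(a/\varepsilon)\le 1.$$
This is positive for $|a|\le c\varepsilon$, and at least $-|a|/2$ otherwise.

Through $j_k$ we thus get an isotopy from $\phi_k$ to an embedding $\phi_k^\varepsilon$. It is supported near $v$ and is Lagrangian there. Taking $G=H$ and $s=1$ instead gives an embedding $\phi_k^0$ of $\Sigma\setminus v$. Near $v$ it equals $j|_{\R^2}$, so it has a cylindrical negative end over $U$ that is independent of $k$.

The embedding $\phi_k^\varepsilon$ agrees with $\phi_k^0$ outside of $\{|a|\le\varepsilon\}$, and the image of this small disc leaves every compact set as $\varepsilon\to0$. The remaining steps deform $\phi_k^0$ on a compact subset of $\Sigma\setminus v$ and inside a compact subset of $X$. They therefore apply to $\phi_k^\varepsilon$ as well, provided that $\varepsilon$ is chosen last.

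Write $L_k=\phi^0_k(\Sigma\setminus v)$. Fix $\tau_0\ll0$ such that $(-\infty,\tau_0+1]\times U$ belongs to the cylindrical end, and such that
\begin{equation}\label{eq:strip}
L_k\cap E_{\tau_0+1}=(-\infty,\tau_0+1]\times\Lambda .
\end{equation}
Put $E=E_{\tau_0}$. The function $|u|+r\sin r$ is positive for $0\le r\le\pi$, and $u$ is positive on $\Lambda_{mid}$. Hence we can fix $t_1>0$ with the following property:
\begin{equation}\label{eq:low}
\text{on $\R\times\Lambda$, if $|t|\le t_1$, and either $p\le t_1$ or we are over $\Lambda_{mid}$, then $\tau<\tau_0$.}
\end{equation}

\emph{Step 2 (Connect the boxes to the lines $\ell_i$):}
On the strip $\R\times\Lambda$, the coordinates $(t,x)$ of \eqref{eq:darboux} near $\ell_1$ and $\ell_2$ induce opposite orientations. Indeed, near both lines $t$ increases downwards and $x$ increases into the strip. Number the lines so that the orientation at $\ell_i$ agrees with that of $R_i$.

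Choose disjoint embedded arcs $\gamma_1,\gamma_2\subset O$ as follows. The arc $\gamma_i$ starts as the segment $\{x=0\}\subset R_i$ and leaves $R_i$ at $t=1$. It continues outside of the rectangles and of $(-\infty,\tau_0+1]\times U$ until it reaches $\ell_i$ at level $\tau_0+1$. It then follows $\ell_i$ down to $t=-t_1$. Subtract a large constant from the $t$-coordinate of the box. Since the orientations agree, the coordinates $(t,x)$ at the two ends extend to coordinates on a neighbourhood of $\gamma_i=\{x=0\}$ in $\Sigma$.

Where $\gamma_i$ leaves $R_i$, the box is a Weinstein chart for the Lagrangian part of $L_k$. Along $\ell_i$, the coordinates \eqref{eq:darboux} give a Weinstein chart after subtracting $df$ from $(z,y)$. Transverse Lagrangian plane fields form a convex set, so the relative Weinstein neighbourhood theorem extends these two charts along $\gamma_i$. Next extend $f$ along all of $\gamma_i$ subject to \eqref{eq:tilt}, by extending $\partial_tf$ and integrating. Then add $df$ back to $(z,y)$. This last change is the identity on $\{x\ge0\}$.

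We obtain Darboux coordinates $(t,z,x,y)$ on a thin neighbourhood $T_i$ of the union of $\phi^0_k(\gamma_i)$ and the rectangle $\{x=y=0,\ 0\le z\le\epsilon\}$ of the box. If $q$ denotes the density of $R_i$, then
$$L_k\cap T_i=\{z=\partial_tf+q(t)\rho(x),\ \ y=\partial_xf\}.$$
We take the $T_i$ so thin that they are disjoint from each other and from the other boxes, and that they meet $E$ only where their coordinates are those of \eqref{eq:darboux}. On all of $T_i$ we write $x+iy=\sqrt{2p}\,e^{i\theta}$.

Choose $0<p_0<t_1/2$ so small that, for all $k$, the discs $\{p\le3p_0\}$ centred on the above arc and rectangle lie in $T_i$. Let $\chi(p)$ be non-increasing, equal to $1$ for $p\le p_0$ and to $0$ for $p\ge2p_0$. In the two boxes, deform $\rho$ linearly to the function that equals $1-\chi(x^2/2)$ for $x\ge0$ and vanishes for $x\le0$. This deformation takes place inside the boxes, and the description of $L_k\cap T_i$ remains valid.

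\emph{Step 3 (Wind):}
Let $s\in[0,1]$. In $T_i$ let $g(t)$ be the primitive of $q$ that vanishes at the start of the box. Thus $g=m$ beyond the box. For $t\le-t_1$, move the point of $L_k$ with coordinates $(t,x)$, $x>0$, to the point with the same $t$ and $p$ and with
\begin{equation}\label{eq:wind1}
z=q(t)(1-\chi(p)),\qquad\theta=-s\,g(t)\chi'(p).
\end{equation}

Let $\psi(t)$ be non-increasing, equal to $1$ for $t\le t_1/2$ and to $0$ for $t\ge t_1$. On the part $t\ge-t_1$ of the strip \eqref{eq:strip}, keep $\tau$ and $r$ fixed, and hence also $t$ and $p$, and put
\begin{equation}\label{eq:wind2}
z=-s\,m\,\psi'(t)\chi(p),\qquad\theta=-s\,m\,\psi(t)\chi'(p).
\end{equation}
Over $\Lambda_{mid}$ we read $\chi\equiv1$, so that there the point of $F$ is fixed and only $z$ changes. The value of $z$ in \eqref{eq:wind2} may be very large. However, it is non-negative, so the point stays in the model.

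Formulas \eqref{eq:wind1} and \eqref{eq:wind2} agree near $t=-t_1$. By \eqref{eq:low}, the points moved by \eqref{eq:wind2} lie in $\{\tau<\tau_0\}$. They form a relatively compact set, since each of them has $p\ge p_0$ or $t\ge t_1/2$. We have thus defined a smooth, compactly supported homotopy of immersions.

These immersions are embeddings. Every moved point lies in $E$ or in some $T_i$. A point of the new surface in $E$ comes from the strip \eqref{eq:strip}. Its original position is determined by $\tau$ together with either its radius $r$ in one of the two discs or its point of $\Lambda_{mid}$. So there are no double points in $E$. In $T_i\setminus E$, the points coming from $\{x\ge0\}$ are distinguished by $(t,p)$ and have $z\ge0$. The points coming from $\{x<0\}$ have $z<0$ by \eqref{eq:tilt}. So there are no double points there either.

We now compute the pull-back of $\omega=dt\wedge dz+dp\wedge d\theta$. Formula \eqref{eq:wind2} describes the graph of the differential of $-sm\psi(t)\chi(p)$, which is Lagrangian. Over $\Lambda_{mid}$ the form $\lambda$ restricts to $t\,dz$, which is closed because $z$ is a function of $t$. For \eqref{eq:wind1} the pull-back is
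$$-(1-s)\,q(t)\chi'(p)\,dt\wedge dp .$$
This form is supported in $R_i$ and vanishes for $s=1$.

Near its support, the surface is polarised for all $s$ by $\langle\partial_z,\partial_\theta\rangle$. For $s=0$ this is the polarisation $\langle\partial_z,\partial_y\rangle$ of the box. Hence \eqref{eq:formal} makes our isotopy a formal isotopy with the required end. Finally, for $k$ near $\partial D^n$ the densities vanish, so only the Lagrangian isotopy of Step 1 takes place.
\end{proof}

Apply Proposition \ref{prp:cancel} to one pair after the other. The result is a family of Lagrangian embeddings with constant formal structures. Nothing changes near $\Sigma\setminus O$, and this set carries $H_1(\Sigma)$. So these embeddings are exact, as are all intermediate embeddings with $k\in\partial D^n$. \qed

\section{Proof of Theorem \ref{thm:rigid}}

\subsection{A toric contact form}
Choose a smooth curve $(p_1,p_2)\colon[0,1]\to\R^2$ of positive curvature that closely approximates the polygonal path
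$$(3,0),\ (3,1),\ (-1,1),\ (-1,-3),\ (0,-3)$$
and has the same endpoints. We require it to be symmetric under $(p_1,p_2)\mapsto(-p_2,-p_1)$. We also require the angle of its outward normal to stay in $(0,3\pi/2)$, with irrational slopes at the ends.

Let $Y=S^3$ be obtained from $[0,1]\times\R^2/\Z^2$ by collapsing the $\theta_2$-circles at $0$ and the $\theta_1$-circles at $1$. Put $\alpha_0=p_1d\theta_1+p_2d\theta_2$. The curve sweeps out the angle $\pi/2+\pi$, so $\ker\alpha_0=\xi_{ot}$.

The Reeb field points along the outward normal. Its closed orbits are the core circles $c$ and $c'$ at $0$ and $1$, together with a torus of orbits for each primitive integral normal $(a,b)$. Let $T$ and $T'$ be the tori with normals $(0,1)$ and $(-1,0)$. Their orbits have action close to $1$, and all other orbits have action greater than $7/4$. Fix two orbits $e,h\subset T$, and let $e',h'\subset T'$ be their images under the symmetry. The orbits $e$ and $h$ are meridians of the solid torus $V\supset c$ bounded by $T$.

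Given $A>2$, we make the usual Morse--Bott perturbation \cite[\S2.2]{Ch} in two stages, keeping the contact structure. First we perturb symmetrically near $T$ and $T'$. Near $T$ we use a factor independent of $\theta_2$, with maximum on $e$ and minimum on $h$. Then we make a much smaller perturbation at the other tori of action less than $A$, and a generic one away from the resulting orbits.

This gives a non-degenerate form $\alpha$, arbitrarily close to $\alpha_0$. Its embedded orbits of action less than $A$ are $c$, $c'$, and two orbits on each of these tori. One of the two is positive hyperbolic. The other is elliptic, and by convexity it has small positive rotation relative to the torus. The orbits $e$ and $e'$ are elliptic.

\begin{lma}\label{lma:barrier}
We have $\FF_e(h)=\FF_{c'}(h)=0$. The only generators of action less than $A$ with $\FF_e\le0$ and $\FF_{c'}\le0$ are $\emptyset$ and $h$. The same holds with $(h',e',c)$ in place of $(h,e,c')$.
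\end{lma}
\begin{proof}
An orbit $(a,b)$ in the interior of $V$ links $e$ exactly $a>0$ times, and $\lk(c,e)=1$. Moreover $\rot(e)>0$, because the torus framing of $e$ is its Seifert framing. The orbit $h$ and the orbits outside of $V$ do not link $e$. So only these can occur when $\FF_e\le0$.

An orbit $(a,b)$ links $c'$ exactly $-a$ times. This number is zero for $h$ and positive outside of $V$. Similarly $\rot(c')>0$, since the normal has negative first component at the end of the curve.
\end{proof}

The next computation is the one behind the vanishing of contact homology for overtwisted manifolds; see \cite{Ya} and \cite[\S3]{We}.

\begin{lma}\label{lma:plane}
For a suitable generic $J$ we have $\partial h=\partial h'=\emptyset$.
\end{lma}
\begin{proof}
By Lemmas \ref{lma:filt} and \ref{lma:barrier}, $\partial h$ is a multiple of $\emptyset$. By the index formula, the curves to be counted are planes.

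Consider the form after the first stage of the perturbation, and take $J$ invariant under rotation of $\theta_2$ near $V$. The invariant holomorphic curves correspond to the gradient lines of the function $\alpha(\partial_{\theta_2})$ on the orbit space. We choose $J$ so that this gradient is tangent to $T$. On $V$, the function has its minimum along $c$, a saddle at $h$, a maximum at $e$, and no other critical points. Hence $\R\times\operatorname{int}V$ is foliated by holomorphic planes transverse to $\R\times c$. All of them are asymptotic to $e$, except for the translates of one plane $P$ asymptotic to $h$. The plane $P$ is embedded and of index one, hence automatically regular \cite{We}.

Any curve from $h$ to $\emptyset$ meets $\R\times c$, since $\lk(h,c)=1$. It misses the planes asymptotic to $e$, since $\lk(h,e)=0$. It therefore meets a translate of $P$. By positivity of intersections it equals that translate, for otherwise it would also meet the neighbouring leaves.

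Since $h$ has minimal action, no breaking is possible. The count thus remains one after the second, sufficiently small, perturbation of the form and of $J$. The same argument applies to $h'$.
\end{proof}

\subsection{The two primitives are not homologous}

\begin{prp}\label{prp:nonzero}
The class $[h+h']\in ECH(Y,\alpha)$ is non-zero.
\end{prp}
\begin{proof}
A half Lutz twist along a knot of self-linking number $-1$ changes the Hopf invariant of the plane field by one \cite[\S4.3]{Ge}. By (E1) and (E2), the group $ECH(Y,\alpha)$ is therefore supported in odd degrees. By Lemma \ref{lma:plane}, the only non-zero odd cycle of action less than $3/2$ is $h+h'$. So it suffices to show that some non-zero class is represented in $ECC^{3/2}$.

\emph{Step 1 (An exact cobordism):} The shear $(p_1,p_2)\mapsto(2p_1+p_2,-p_1)$ fixes the ray spanned by $(-1,1)$. Apply it to the part of our curve beyond this ray. The result is a curve in the upper half plane, close to the path
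$$(3,0),\ (3,1),\ (-5,1),\ (-3,0),$$
with a corner on the ray. Surround it by an arc of positive curvature from the positive to the negative $p_1$-axis. Take this arc of height less than $5/4$, with normal angles in $(0,\pi)$ and irrational slopes at the ends.

The region between the two curves is convex at the corner. Place a node on the ray inside this region, with a cut running down to the corner and with the above shear as monodromy. This is an almost toric base diagram \cite{Sy}. It defines a symplectic cobordism $W$ with bottom $(Y,\alpha_0)$, whose top is a toric form on the standard Stein fillable $S^1\times S^2$.

Smoothly, $W$ consists of one two-handle. It is attached along the vanishing cycle, which is the unknot $(1,1)$. Since the top is $S^1\times S^2$, the framing is zero.

The primitive $p_1d\theta_1+p_2d\theta_2$ is defined near $\partial W$. The obstruction to extending it lies in $H^2(W,\partial W;\R)\cong\R$ and is detected by the co-core. The co-core is the Lagrangian disc over the part of the ray above the node, and its boundary is Legendrian. So the obstruction vanishes and $W$ is exact. It remains exact after small perturbations of the two contact forms.

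\emph{Step 2 (A class of low degree):} Attaching a three-handle to the top of $W$ gives a product cobordism. Let $y\in ECH(S^1\times S^2)$ be the image of the lowest class of $S^3$ under the map of the three-handle. By (E2), $\Phi(W)y\ne0$ and $Uy=0$. Since $[\emptyset]\ne0$ in $ECH(S^1\times S^2)$, the class $y$ lies in degrees $I\le1$.

\emph{Step 3 (Its action):} By (E3), applied to a trivial cobordism from a fixed larger form, $y$ is represented below an action bound that is uniform for all small perturbations of the top form. Make the Morse--Bott perturbation up to this bound.

Consider a null-homologous generator below the bound. List its orbits $(a_i,b_i)$, with multiplicity, in their order along the arc. The two cores are elliptic with positive rotation, and we list them as $(\pm1,0)$. The standard computation of the ECH index for toric forms (see \cite{Ch}) gives the following three terms. The relative Chern number is $\sum b_i$. The Conley--Zehnder term is at least the number of elliptic orbits in the list. The relative self-intersection number is
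$$\sum_j b_j\Bigl(\sum_{i<j}a_i+\sum_{i\le j}a_i\Bigr).$$
This is non-negative, because $b_j\ge0$, the positive $a_i$ precede the negative ones, and $\sum a_i=0$. Hence
$$I\ \ge\ \sum b_i+\#\{\text{elliptic orbits in the list}\}.$$
The only such generators with $I\le1$ are thus $\emptyset$ and the hyperbolic orbit $(0,1)$. Both have action less than $3/2$. So $y$ is represented in $ECC^{3/2}$, and by (E3) the same is true of $\Phi(W)y\neq0$.
\end{proof}

\subsection{The two tori}
A formal Lagrangian structure on a torus $L\subset SY$ identifies its normal bundle with $T^*T^2$, up to homotopy. Push a loop off $L$ along a constant covector and take its linking number with $L$. This defines the {\bf linking class} $\sigma_L\in H^1(L;\Z)$, which is invariant under formal isotopy; compare \cite{EP}.

Take the Clifford torus in a Darboux ball, with its unitary tangent frame $G=\operatorname{diag}(ie^{i\vartheta_1},ie^{i\vartheta_2})$. Consider two loops in $SO(4)$. The loop $g_0(\vartheta)$ fixes $\R^2$ and rotates $i\R^2$ by the angle $\vartheta$, and $g_1(\vartheta)=\operatorname{diag}(e^{-i\vartheta},1)$. Both are non-contractible, so they are joined by a homotopy $g_s$. Then
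$$G\cdot g_s(\vartheta_1+\vartheta_2)|_{\R^2}$$
is a formal Lagrangian structure.

Its Maslov class vanishes, since $\det(Gg_1)$ is constant. Its push-off is along $Gg_0(ie_1)$. Along each circle factor this field turns once relative to $G(ie_1)$. The push-off along $G(ie_1)$ is unlinked, because it lies inside the round sphere containing the torus. So the linking class takes the value $\pm1$ on both factors.

Let $\Delta$ be a disc $\{\theta_1=\text{const},\ \arg(p_1,p_2)\in[0,\pi]\}$ that misses $e$. It is an overtwisted disc, and it also misses $c'$. Hence $Y\setminus(e\cup c'\cup\Delta)$ is connected and overtwisted at infinity. By Theorem \ref{thm:flex} and the symmetry, the formal torus above is formally isotopic to exact Lagrangian tori
$$L\subset S(Y\setminus(e\cup c')),\qquad L'\subset S(Y\setminus(e'\cup c)).$$
They are smoothly unknotted and have vanishing Maslov class.

\subsection{Luttinger surgery}
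Suppose that $\Psi(L)=L'$ for a Hamiltonian diffeomorphism $\Psi$, which we may take to be compactly supported. After a translation, the tori and the support of $\Psi$ lie in $\{0<\tau<\tau_1\}$ for some $\tau_1$. Put $A=2e^{\tau_1}$, and choose $\alpha$ and $J$ as above, with $\alpha$ so close to $\alpha_0$ that this inclusion persists. The torus $L$ is disjoint from both of the symplectic surfaces
$$Z_0=\R\times(e\cup c'),\qquad Z_1=\Psi^{-1}(\R\times(e'\cup c)).$$

Since $L$ is exact, we can add a compactly supported exact form to $\lambda$ so that it becomes the canonical form $p\,dq$ on a Weinstein neighbourhood of $L$. We take this neighbourhood disjoint from $Z_0\cup Z_1$. Choose $l\in H_1(L)=\Z^2$ with $\sigma_L(l)=1$, and put
$$H(p)=\langle p,l\rangle\arg(p)/2\pi .$$
The gradient of this multivalued function is well defined modulo $\Z^2$. Since $H$ is homogeneous of degree one, the map $(q,p)\mapsto(q+\nabla H(p),p)$ preserves $p\,dq$ on the complement of the zero section.

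Remove $L$ from $[0,\tau_1]\times Y$ and glue the neighbourhood back by this map. This Luttinger surgery produces an exact cobordism $X_L$ with top $(Y,e^{\tau_1}\alpha)$ and bottom $(Y,\alpha)$. We identify the complexes of the two ends by scaling.

The first homology of the complement of $L$ is freely generated by the meridian $\mu$, and the surgery kills $\mu+l=2\mu$. Hence $H_1(X_L)=\Z/2$. The Euler characteristic is still zero, so $b_2(X_L)=0$, and $X_L$ has exactly two spin$^c$ structures. By (E2),
\begin{equation}\label{eq:zero}
\Phi(X_L)=\mathrm{id}+\mathrm{id}=0 .
\end{equation}

On the other hand, choose compatible almost complex structures $J_0$ and $J_1$ on the completion of $X_L$, given by $J$ on the ends, for which $Z_0$ and $Z_1$ respectively are holomorphic. By (E3) and Lemmas \ref{lma:filt} and \ref{lma:barrier}, $\Phi_{J_0}h$ is a combination of $h$ and $\emptyset$. The coefficient of $h$ is one, because
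$$\partial\Phi_{J_0}h=\Phi_{J_0}\emptyset=\emptyset .$$
Since $\emptyset=\partial h$, it follows that $\Phi_{J_0}h\equiv h$ modulo boundaries. In the same way $\Phi_{J_1}h'\equiv h'$. Moreover,
$$\Phi_{J_0}h'-\Phi_{J_1}h'=\partial Kh'+K\emptyset$$
is a boundary, because $K\emptyset$ is a multiple of $\emptyset$. We conclude that
$$\Phi(X_L)[h+h']=[h+h'].$$
By Proposition \ref{prp:nonzero} this contradicts \eqref{eq:zero}. Hence $L$ and $L'$ are not Hamiltonian isotopic. \qed

\end{document}
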